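\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{{\rm ul}}
\newcommand{\HS}{{\rm HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title[Benjamin--Ono periodic waves under localized perturbations]{Nonlinear stability of Benjamin--Ono periodic waves\\ under localized perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic traveling waves of the Benjamin--Ono equation are nonlinearly stable, up to a phase modulation, under perturbations in $H^s(\R)$ for every $s>-\frac12$. The proof includes global well-posedness near the wave. The same estimate holds for multiple-periodic perturbations, with constants independent of the period. We also find the decay rate that keeps the modulation bounded in space and time: it is bounded for perturbations of order $|x|^{-\alpha}$ with $\alpha>1$, and it can be unbounded for $\alpha=1$.
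\end{abstract}
\maketitle

\section{Introduction}

Internal waves in a deep stratified fluid are modeled by the Benjamin--Ono (BO) equation \cite{Ben,Ono}
\begin{equation}\label{BO}
u_t+2uu_x-|D|u_x=0,\qquad D=-i\partial_x,
\end{equation}
where $u(x,t)$ is real. Up to scaling, translations and Galilean boosts, its periodic traveling waves are $u=U(x-ct)$ with
\begin{equation}\label{wave}
U(x)=\frac{\sinh\phi}{\cos x+\cosh\phi},\qquad c=\coth\phi,\qquad \phi>0.
\end{equation}
We fix $\phi$ and study solutions with initial data $U+v_0$. The real perturbation $v_0$ lives on $\M$, which is either the line $\R$ or the circle $\T_N=\R/2\pi N\mathbb{Z}$ with $N\in\mathbb N$. The Lebesgue measure on $\T_N$ is not normalized.

\subsection{Motivations and earlier work}

Linear stability of the waves (\ref{wave}) goes back to Spector and Miloh \cite{SM}. Their orbital stability in $H^{1/2}(\T_1)$ is due to Angulo Pava and Natali \cite{AN}. G\'erard, Kappeler and Topalov \cite{GKT} proved that the BO equation is well posed on the circle in $H^s$ exactly for $s>-\frac12$, and that all traveling waves are orbitally stable in this range. After rescaling, their theorem applies on $\T_N$ for each fixed $N$. On the line, well-posedness for decaying data with $s>-\frac12$ is due to Killip, Laurens and Vi\c san \cite{KLV}, and stability of multi-solitons down to this threshold is due to Badreddine, Killip and Vi\c san \cite{BKV}.

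Chen, Grant and Pelinovsky \cite{CGP} recently built a Lyapunov functional for (\ref{wave}) from three conserved quantities. They showed that its second variation is nonnegative on $H^1(\R)$ and deduced orbital stability in $H^1(\T_N)$ for fixed $N$. Their coercivity constant tends to zero as $N\to\infty$. They asked about stability at low regularity, about stability under decaying perturbations, and whether the resulting modulation of the wave stays bounded in space and time. The last question is prompted by the absence of phase shifts in the soliton--wave interactions of \cite{CP}.

For the Korteweg--de Vries (KdV) equation, stability of periodic waves under localized perturbations was obtained by Bukieda and de Rijk \cite{BdR}, in $H^2(\R)$ and in higher Sobolev spaces. We adopt their notion of modulational stability. Well-posedness for rough perturbations of these KdV waves is due to Laurens \cite{Lau}. We know of no counterpart of either result for the BO equation.

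{\em The aim of this paper is to prove stability of the waves (\ref{wave}) on the line for all $s>-\frac12$, and to decide when the modulation is bounded.}

\subsection{Main results and consequences}

We read the modulation off the first harmonic of the solution. Fix a Fourier multiplier $\Delta$ whose symbol is real, belongs to $C_c^\infty(\frac12,\frac32)$, and equals $1$ at the frequency $1$. Then $\Delta U=-e^{-\phi}e^{ix}$. If $\Delta u$ has no zeros, the {\em phase} of $u$ is the continuous function $\gamma(x,t)$ defined by
\begin{equation}\label{phase}
\Delta u=-|\Delta u|\,e^{i(x-ct+\gamma)},\qquad |\gamma(x,0)|<\pi .
\end{equation}

\begin{theorem}\label{th-main}
Let $s>-\frac12$. There exist $\delta>0$ and constants $C_j$, $j\ge0$, which depend on $\phi$ and $s$ but not on $\M$, with the following properties.
\begin{itemize}
\item[(a)] The map $(v_0,t)\mapsto u(\cdot,t)-U(\cdot-ct)$ extends from smooth data to a continuous map from $\{\|v_0\|_{H^s(\M)}<\delta\}\times\R$ to $H^s(\M)$.
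\item[(b)] If $\eps=\|v_0\|_{H^s(\M)}<\delta$, then $\Delta u$ has no zeros, and for all $t\in\R$ and $j\geq0$,
\begin{equation}\label{main}
\|u-U(\cdot-ct+\gamma)\|_{H^s(\M)}+\|\gamma_x\|_{H^j(\M)}+\frac{\|\gamma\|_{L^2(\M)}}{1+|t|}\le C_j\,\eps .
\end{equation}
\end{itemize}
\end{theorem}

As in \cite{GKT,KLV}, rough solutions are understood as limits of smooth ones. Part (a) is new only on the line. On $\T_N$, the bound (\ref{main}) and the Poincar\'e inequality give
$$
\inf_{\theta\in\R}\|u(\cdot,t)-U(\cdot-\theta)\|_{H^s(\T_N)}\le CN\eps .
$$
This contains the orbital stability theorems of \cite{CGP,GKT} for the waves (\ref{wave}), now with a linear estimate and with a radius $\delta$ independent of $N$.

On the line, (\ref{main}) gives $\|\gamma(\cdot,t)\|_{L^\infty}\le C\eps(1+|t|)^{1/2}$. The next theorem shows when this growth takes place.

\begin{theorem}\label{th-phase}
Let $\M=\R$.
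\begin{itemize}
\item[(a)] There exist $\delta,C>0$ such that, if $\|v_0\|_{L^2}<\delta$, then
$$
\sup_{(x,t)\in\R^2}|\gamma(x,t)|\le C\big(1+A(v_0)^2\big),\qquad A(v_0):=\int_\R|v_0(x)|\log^2(2+|x|)\,dx .
$$
\item[(b)] Let $\frac12<\alpha\le1$ and $v_0=\sigma(1+x^2)^{-\alpha/2}$ with $\sigma>0$ sufficiently small. Then there is $c_0>0$ such that, for all large $t$,
$$
\min\big\{\|\gamma(\cdot,t)\|_{L^\infty},\ t^{-1/2}\|\gamma(\cdot,t)\|_{L^2}\big\}\ge
c_0\begin{cases}t^{1-\alpha},&\alpha<1,\\ \log t,&\alpha=1.\end{cases}
$$
\end{itemize}
\end{theorem}

Thus $\alpha=1$ is the exact threshold among power decay rates. The conclusion does not depend on the choice (\ref{phase}). Indeed, the argument of Section \ref{sec-demod} shows that any other modulation satisfying the first two bounds in (\ref{main}) differs from $\gamma$ by $O(\eps)$ and a constant in $x$, while the proof of (b) involves only $\gamma_x$.

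In case (b) the solution does not stay uniformly close to the translates of $U$, so the modulation in Theorem \ref{th-main} is necessary. Letting $\alpha\downarrow\frac12$ shows that the power of $1+|t|$ in (\ref{main}) cannot be lowered. In particular, the improvement to $(1+|t|)^{1/2}$ conjectured in \cite{BdR} for the KdV equation is false for the BO equation. We do not claim that the bound in (a) tends to zero with $v_0$, and we do not treat multi-phase waves or asymptotic stability.

\subsection{Methods and organization}

Our Lyapunov functional is a perfect square, $\|(L-\lambda_0)m\|^2_{L^2}$. Here $L$ is the Lax operator, $\lambda_0$ is the bottom of its spectrum at the wave, and $m$ is the positive-frequency part of $u$. Section \ref{sec-lax} adapts the Lax pair of \cite{BK,Nak}, in the form used in \cite{KLV}, to the periodic background. It also contains a version of the commutator identity behind G\'erard's explicit formula \cite{Ger}.

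In Section \ref{sec-coer} we prove coercivity with no appeal to the second variation. If the functional is small, then $m$ nearly solves a Riccati equation and takes values near a circle. The computation is related to Wu's identity \cite{Wu}. The description of multi-solitons through eigenfunctions of $L$ in \cite{BKV,Sun} is a precursor of this approach.

Theorem \ref{th-main} is proved in Section \ref{sec-stab}. We regularize $m$ by a resolvent, as in \cite{KLV}. We then reach rough data by combining G\'erard's identity with compactness, an idea used for another equation in \cite{KLV2}.

Theorem \ref{th-phase}(a) is proved in Section \ref{sec-bound}. We express the linearized BO flow through the squared modulus of the Lax propagator. This bounds the phase by a spectral shift, which we estimate by spectral averaging \cite{BS} and a Birman--Schwinger argument (compare \cite{Wu}). Theorem \ref{th-phase}(b) is proved in Section \ref{sec-grow}, where we justify the linearized Whitham equations of \cite{DK} for the phase.

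\section{Lax pair on the periodic background}\label{sec-lax}

\subsection{Function spaces}

Let $\Pi$ be the projection onto frequencies $\xi\ge0$. We put $\Pi_-=1-\Pi$, $H^\sigma_+=\Pi H^\sigma$, $T_uf=\Pi(uf)$, $L_u=D-T_u$, and $\langle f,g\rangle=\int f\bar g$. If a function on $\R$ is the sum of a periodic function and an $H^\sigma$ function, then $\Pi$ acts on the two parts separately.

We write $[f]$ for the mean of $f$ on $\T_N$, and set $[f]=0$ on $\R$. As a constant function, $[f]$ satisfies $\|[f]\|_{H^{\tau}}\le\|f\|_{H^\sigma}$ for all $\sigma,\tau$. Implicit constants never depend on $\M$.

Let $H^\sigma_\ul$ be the uniformly local Sobolev space. The usual product law and a partition of unity give
\begin{equation}\label{prod}
\|fg\|_{H^\tau}\lesssim\|f\|_{H^{\sigma_1}_\ul}\|g\|_{H^{\sigma_2}}\quad\text{if}\quad
\tau\le\min(\sigma_1,\sigma_2),\quad \sigma_1+\sigma_2\geq0,\quad \sigma_1+\sigma_2-\tau>\tfrac12 .
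\end{equation}
If $f$ and $g$ have only nonnegative frequencies, then $\widehat{fg}(\xi)$ involves only frequencies in $[0,\xi]$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{hardy}
\|fg\|_{H^{-\sigma_1-\sigma_2-1}}\lesssim\|f\|_{H^{-\sigma_1}}\|g\|_{H^{-\sigma_2}},\qquad\sigma_1,\sigma_2\ge0 .
\end{equation}

\begin{proposition}\label{p-norm}
Let $s>-\frac12$ and $\Lambda>0$. For all large $\kappa$, the following holds uniformly over real $u$ with $\|u\|_{H^s_\ul}\le\Lambda$. The operator $L_u+\kappa$ is positive, it is an isomorphism $H^{\tau+1}_+\to H^\tau_+$ for $-\frac12\le\tau\le s$, and
$$
\|(L_u+\kappa)^\sigma f\|_{L^2}\simeq\|f\|_{H^\sigma},\qquad |\sigma|\le s+1 .
$$
\end{proposition}

\begin{proof}
Put $\nu=\frac12\min(1,s+\frac12)$. By (\ref{prod}), $\|T_uf\|_{H^\tau}\lesssim\Lambda\|f\|_{H^{\tau+1-\nu}}$. Hence $T_u(D+\kappa)^{-1}$ has norm $O(\Lambda\kappa^{-\nu})$ on $H^\tau_+$, which gives the isomorphisms. The case $\tau=-\frac12$ also shows that the quadratic forms of $L_u+\kappa$ and $D+\kappa$ are comparable. This gives positivity and, by interpolation, the norm equivalence for $|\sigma|\le\frac12$. The isomorphisms extend it in unit steps to $\sigma\le s+1$. Negative $\sigma$ follow by duality.
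\end{proof}

\subsection{The conserved functional}

Set $\rho=e^{-\phi}$, $a=(1-\rho^2)^{-1}>1$, and $M(x)=(1+\rho e^{ix})^{-1}$. Then
\begin{equation}\label{M}
c=2a-1,\quad U=M+\bar M-1,\quad |M|^2=aU,\quad DM=M^2-M,\quad L_UM=-aM .
\end{equation}
We write $U^t=U(\cdot-ct)$, and similarly for other periodic functions.

On $\T_N$ we may assume that $[v_0]=0$. Indeed, with $\mu=[v_0]$, the substitution $u=\mu+\tilde u(x-2\mu t,t)$ preserves (\ref{BO}) and gives $\gamma=\tilde\gamma(x-2\mu t,t)-2\mu t$. Since $\|\mu\|_{H^s(\T_N)}\le\eps$, the bound (\ref{main}) for $\tilde u$ implies that for $u$.

For $u=U^t+v$, define
\begin{equation}\label{r}
m=M^t+\Pi v,\qquad r=(L+a)m=(L+a)\Pi v-\Pi(vM^t),
\end{equation}
where $L=L(t)=L_{u(t)}$. Note that $u=m+\bar m-1$, and that $r\in H^\infty_+$ if $v\in H^\infty$. The second operator of the Lax pair is
\begin{equation}\label{P}
P=-i\partial_x^2-2\partial_xT_u+2m_x=i\partial_x^2+2\partial_xL+2m_x=iL^2+B,\qquad B=i(T_{|D|u}-T_u^2).
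\end{equation}

\begin{proposition}\label{p-lax}
For every real $v_0\in H^\infty$, equation (\ref{BO}) has a unique global solution with $v\in C^\infty(\R,H^\infty)$. The equation $f_t=Pf$ has a unitary propagator $W(t)$ on $L^2_+$, which preserves $H^\infty_+$. Moreover,
$$
L(t)=W(t)L(0)W(t)^*,\qquad m_t=Pm,\qquad r(t)=W(t)r(0).
$$
\end{proposition}

\begin{proof}
All derivatives of $U$ are bounded. Hence the classical energy method (see \cite{ABFS}) gives a unique local solution, which depends smoothly on parameters and persists while $\|v\|_{H^2}$ is bounded.

We compute on the algebra generated by $H^\infty_+$ and the smooth periodic functions with nonnegative frequencies. For $f$ in this algebra, $T_{\bar f}T_u=T_{\bar fu}$ and $T_uT_f=T_{uf}$. Since $i|D|u=m_x-\bar m_x$, we get
$$
[P,L]=[B,L]=-T_{|D|u_x}+2T_{\bar m_x}T_u+2T_uT_{m_x}=-T_{u_t}=L_t .
$$
Also $\Pi(u^2)=2T_um-m^2$, so applying $\Pi$ to (\ref{BO}) gives $m_t=Pm$. Hence $r_t=Pr$. The operator $B$ is skew-adjoint and bounded on every $H^j_+$. If $W_0$ is its propagator, then $W=W_0e^{itL(0)^2}$ has the stated properties.

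Finally, $\frac{d}{dt}\|v\|^2_{L^2}=-2\int U^t_xv^2$, so $\|v\|_{L^2}$ is bounded on bounded time intervals. On such an interval, Proposition \ref{p-norm} with $s=0$ and the conservation of $\|(L+\kappa)r\|_{L^2}$ bound $\|r\|_{H^1}$. By (\ref{r}),
$$
(L+\kappa)\Pi v=r+(\kappa-a)\Pi v+\Pi(vM^t).
$$
Proposition \ref{p-norm} with $s=0$ and then $s=1$ bounds $v$ in $H^1$ and then in $H^2$. Thus the solution is global.
\end{proof}

In particular, $\|r\|^2_{L^2}$ is conserved. We write $f_-=\Pi_-(uf)$, so that $Lf=Df-uf+f_-$. By (\ref{P}), any two solutions of $f_t=Pf$ satisfy
\begin{equation}\label{bilinear}
(f\bar g)_t=\partial_x\big(\bar gDf+f\overline{Dg}-2uf\bar g\big)+2\bar g\,\partial_xf_-+2f\,\partial_x\overline{g_-}.
\end{equation}

\subsection{Evolution of the position operator}

In this subsection $\M=\R$.

\begin{proposition}\label{p-virial}
Let $f_0,F_0\in H^\infty_+$ and $\nu\in\mathbb C$ satisfy $xf_0=\nu+F_0$. Then
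$$
(x+2tL(t))Wf_0=\nu+WF_0,\qquad (x-2tL(0))W^*f_0=\nu+W^*F_0 .
$$
\end{proposition}

\begin{proof}
Let $f=Wf_0$, $b=iR/(x+iR)$, and $\beta=xb=iR(1-b)$, so that $\beta_x=b^2$. If $G$ is holomorphic in the lower half-plane, and either bounded or in $\Pi_-L^2$, then $\Pi(bG)=G(-iR)\,b$. Therefore
\begin{align*}
[P,\beta]f&=2b^2Lf-i\beta_{xx}f-2f_-(-iR)\,b^2,\\
Pb&=-ib_{xx}-2\big(m+\overline{m(iR)}-1\big)b_x .
\end{align*}
As $R\to\infty$, we have $\|b^2\|_{L^2}=O(R^{1/2})$ and $f_-(-iR)=o(R^{-1/2})$. So $[P,\beta]f\to2Lf$ and $Pb\to0$ in $L^2$, boundedly on compact time intervals.

Hence $F_R=\beta f+2tLf-\nu b$ satisfies $(\partial_t-P)F_R\to0$ in $L^1_{\rm loc}(\R,L^2)$, and $F_R(0)=bF_0\to F_0$. It follows that $F_R(t)\to WF_0$, which is the first identity. The second follows by exchanging the initial and final times.
\end{proof}

For $\Im z>0$, let $k_z=(x-\bar z)^{-1}$. These functions span a dense subspace of $L^2_+$, and
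\begin{equation}\label{kz}
(x-\bar z+2tL(t))Wk_z=1,\qquad (x-\bar z-2tL(0))W^*k_z=1 .
\end{equation}
We also need the uniqueness property
\begin{equation}\label{unique}
(x-\bar z)f=2tL_uf\quad\Rightarrow\quad f=0 .
\end{equation}
It holds if $f\in H^{1/2}_+$ and $u\in H^s_\ul$ with $s>-\frac12$, or if $f\in L^2_+$ and $u\in L^\infty$. To see this, pair the equation with $\omega(x/R)f$, where $\omega\in C_c^\infty$ is real and $\omega(0)=1$, and take imaginary parts. As $R\to\infty$, the left side tends to $\Im z\,\|f\|_{L^2}^2$ and the right side tends to zero.

\section{Coercivity of the Lyapunov functional}\label{sec-coer}

By (\ref{M}), the function $M$ solves a Riccati equation and takes values on the circle $|\zeta-a|^2=a(a-1)$. For $\psi\in M^t+H^{s+1}_+$, we measure the failure of these two properties by
\begin{equation}\label{hw}
h=D\psi-\psi^2+\psi,\qquad w=|\psi|^2-a(\psi+\bar\psi-1)=|\psi-a|^2-a(a-1),
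\end{equation}
and we set $\mathcal E=\|h\|_{H^s}+\|w\|_{H^{s+1}}$. Since $\Pi(\bar\psi-1)=[\bar\psi-1]$, we have
\begin{equation}\label{defect}
(L_{\psi+\bar\psi-1}+a)\psi=h-\Pi w-a[\bar\psi-1].
\end{equation}
The following proposition shows that this single quantity controls the distance to a modulated wave.

\begin{proposition}\label{p-coer}
Let $s>-\frac12$. There exist $\delta_0,\Lambda_0>0$ such that the following statements hold whenever $\mathcal E\le\delta_0$.
\begin{itemize}
\item[(a)] We have $\|\psi\|_{H^{s+1}_\ul}\le\Lambda_0$, and there is a continuous real function $\theta$ with
$$
\|\psi-M(\theta)\|_{H^{s+1}}+\|\theta_x-1\|_{H^s}\lesssim\mathcal E .
$$
\item[(b)] For all $n\in H^{s+1}_+$, we have $\|n\|_{H^{s+1}}\lesssim\|(D+a-\psi)n\|_{H^s}$.
\item[(c)] We have $\mathcal E\lesssim\|h-\Pi w\|_{H^s}+\|[\psi-1]\|_{L^2}$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Since $\|w\|_{L^\infty}\lesssim\delta_0$, the values of $\psi$ are close to the circle. This circle lies in $\Re\zeta>\frac12$ and does not pass through $1$. Iterating $\psi_x=i(\psi^2-\psi+h)$ bounds $\psi$ in $H^{s+1}_\ul$. Every smooth function of $\psi$, defined near the circle, is then bounded in this algebra as well.

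The function $g=1/\psi-1$ satisfies
$$
|g|^2=\rho^2+\frac{w}{a|\psi|^2},\qquad Dg=g-\frac h{\psi^2}.
$$
Let $\theta=\arg g$. Then
$$
\theta_x-1=-\Re\frac{h}{\psi(1-\psi)},\qquad
\psi-M(\theta)=-\frac{\psi M(\theta)e^{i\theta}}{a|\psi|^2(\rho+|g|)}\,w,
$$
and (a) follows from (\ref{prod}).

(b) The function $\psi$ is bounded and holomorphic in the upper half-plane, and $\Re\psi>\frac12$ there by the Poisson formula. Hence $1/\psi$ is also bounded and holomorphic, and $f=n/\psi\in H^{s+1}_+$. By (\ref{hw}),
$$
(D+a-\psi)n=\psi\,(D+a-1)f+hf .
$$
Since $a>1$, the operator $D+a-1:H^{s+1}_+\to H^s_+$ is invertible. Therefore
$$
\|f\|_{H^{s+1}}\lesssim\|(D+a-\psi)n\|_{H^s}+\delta_0\|f\|_{H^{s+1}},
$$
which proves (b) for small $\delta_0$.

(c) Let $\mathcal E_0$ be the right side of (c). Since $[h]=-[\psi][\psi-1]$ and $[w]=[h]-[h-\Pi w]$, we have $\|[w]\|_{L^2}\lesssim\mathcal E_0$. Put $n=\Pi w-\frac12[w]$. Then $w=n+\bar n$ and $\|h-n\|_{H^s}\lesssim\mathcal E_0$. We differentiate $w$ and use
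\begin{equation}\label{aux}
(\bar\psi-a)D\psi=(\psi-1)w+a|\psi-1|^2+(\bar\psi-a)h .
\end{equation}
This gives $Dw=(\psi-\bar\psi)w+(\bar\psi-a)h-(\psi-a)\bar h$. Equivalently,
$$
F-\bar F=Z-\bar Z,\qquad\text{where}\quad F=(D+a-\psi)n,\quad Z=(\bar\psi-a)(h-n).
$$
Since $F\in H^s_+$, we conclude that
\begin{equation}\label{neq}
(D+a-\psi)n=\Pi(Z-\bar Z)+[\bar F],\qquad [F]=\tfrac12(a-[\psi])[w].
\end{equation}
By (b), $\|n\|_{H^{s+1}}\lesssim\mathcal E_0$. This bounds both $w$ and $h$.
\end{proof}

\section{Stability and well-posedness in Theorem \ref{th-main}}\label{sec-stab}

We first prove (\ref{main}) for smooth solutions with $\eps=\|v_0\|_{H^s}$ small. We then pass to rough data.

\subsection{A priori bounds}

Choose $\Lambda$ such that $\|\psi+\bar\psi-1+q+\bar q\|_{H^s_\ul}\le\Lambda/2$ whenever $\|\psi\|_{H^{s+1}_\ul}\le\Lambda_0$ and $\|q\|_{H^s}\le1$. Fix the corresponding $\kappa$ in Proposition \ref{p-norm}. As long as $\|u\|_{H^s_\ul}\le\Lambda$, define
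$$
q=(L+\kappa)^{-1}r,\qquad\psi=m-q .
$$
Both functions solve $f_t=Pf$. By (\ref{r}),
\begin{equation}\label{psi}
(L+a)\psi=(\kappa-a)q,\qquad
\psi-M^t=(L+\kappa)^{-1}\big((\kappa-a)\Pi v+\Pi(vM^t)\big).
\end{equation}
At $t=0$, the second formula gives $\|\psi-M\|_{H^{s+1}}\lesssim\eps$, and so $\|q\|_{H^s}+\mathcal E\lesssim\eps$.

Since $\|(L+\kappa)^sq\|_{L^2}$ is conserved, $\|q(t)\|_{H^s}\lesssim\eps$ as long as $\|u\|_{H^s_\ul}\le\Lambda$. Since $u=\psi+\bar\psi-1+q+\bar q$, the first formula in (\ref{psi}) and (\ref{defect}) give
\begin{equation}\label{hq}
h-\Pi w=(\kappa-a)q+\Pi\big((q+\bar q)\psi\big)-a[\bar q],\qquad[\psi-1]=-[q].
\end{equation}
If also $\mathcal E\le\delta_0$, then Proposition \ref{p-coer} yields $\mathcal E\lesssim\eps$ and $\|u\|_{H^s_\ul}\le\Lambda/2$. For small $\eps$, a continuity argument therefore shows that, for all $t\in\R$,
\begin{equation}\label{apriori}
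\|u\|_{H^s_\ul}\le\Lambda,\qquad
\|q\|_{H^s}+\mathcal E+\|u-U(\theta)\|_{H^s}+\|\theta_x-1\|_{H^s}\lesssim\eps .
\end{equation}

Next we insert (\ref{psi}) into the second form of $P$ in (\ref{P}), and use $\psi_x=i(\psi^2-\psi+h)$. This gives
\begin{equation}\label{psit}
\psi_t+c\psi_x=\partial_x\big(2(\kappa-a+\psi)q-h\big)-2i(\psi^2-\psi+h)q .
\end{equation}
By (\ref{prod}) and (\ref{hardy}), the right side is $O(\eps)$ in $H^{-2}$.

\subsection{Estimates for the phase}\label{sec-demod}

Let $\Delta_1$ be a multiplier with a $C_c^\infty$ symbol and with convolution kernel $k$. Then
$$
\big|\Delta_1(U\circ\theta)-(\Delta_1U)\circ\theta\big|(x)\lesssim\int|k(y)|\,|\theta(x-y)-\theta(x)+y|\,dy .
$$
Moreover, $\|\theta(\cdot-y)-\theta+y\|_{L^2}\lesssim(1+|y|)\|\theta_x-1\|_{H^{-1}}$. Taking $\Delta_1=\Delta$ and $\Delta_1=(D-1)\Delta$, we obtain from (\ref{apriori}) that
$$
\|e^{-i\theta}\Delta u+\rho\|_{L^2}+\|(D-1)\Delta u\|_{H^j}\lesssim\eps .
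$$
The derivative of $e^{-i\theta}\Delta u$ equals $ie^{-i\theta}\big((D-1)\Delta u-(\theta_x-1)\Delta u\big)$, which is $O(\eps)$ in $H^s$. Hence $e^{-i\theta}\Delta u+\rho$ is $O(\eps)$ in $H^{s+1}\subset L^\infty$.

It follows that $|\Delta u|\ge\rho/2$, so that $\gamma$ is defined. After a shift of $\theta$ by a multiple of $2\pi$, we also have $\|x-ct+\gamma-\theta\|_{H^{s+1}}\lesssim\eps$. Together with (\ref{apriori}), this bounds the first term in (\ref{main}). The second term is bounded because $\gamma_x=\Re\big((D-1)\Delta u/\Delta u\big)$.

For the third term, let $\gamma_1$ be the phase of $\Delta\psi=\Delta u-\Delta q$. Then $\|\gamma-\gamma_1\|_{L^2}\lesssim\eps$ and $\|\gamma(\cdot,0)\|_{L^2}\lesssim\eps$. By (\ref{psit}),
$$
\|(\partial_t+c\partial_x)\gamma_1\|_{L^2}=\Big\|\Im\frac{\Delta(\psi_t+c\psi_x)}{\Delta\psi}\Big\|_{L^2}\lesssim\eps .
$$
This proves (\ref{main}) for smooth solutions. From (\ref{main}) and (\ref{psi}) we also get
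\begin{equation}\label{growth}
\|v(t)\|_{H^s}+\|\psi(t)-M^t\|_{H^{s+1}}\lesssim\eps(1+|t|).
\end{equation}

\subsection{Passage to rough data}

On $\T_N$, part (a) of Theorem \ref{th-main} is contained in \cite{GKT,KLV}. On the line it is a consequence of the next proposition, because any two approximating sequences can be interlaced. The bound (\ref{main}) then passes to the limit, since $\gamma$ depends continuously on $\Delta v$. This completes the proof of Theorem \ref{th-main}.

\begin{proposition}\label{p-limit}
Let $\M=\R$. Let $v_{0,j}\in H^\infty$ converge in $H^s$ to $v_0$, where $\|v_0\|_{H^s}<\delta$, and let $t_j\to t$. Then $v_j(t_j)$ converges in $H^s$.
\end{proposition}

\begin{proof}
A subscript $j$ refers to the $j$th solution at time $t_j$, unless another time is shown.

\underline{Convergence of the propagators.} By (\ref{apriori}) and Proposition \ref{p-norm}, the operators $W_j$ and $W_j^*$ are uniformly bounded on $H^\sigma_+$ for $|\sigma|\le s+1$. In particular, $W_j^*k_z$ is bounded in $H^{1/2}$. By (\ref{kz}), $W_j^*k_z=k_z+k_zG_j$ with $G_j$ bounded in $H^{-1/2}$. So this sequence is precompact in $H^{-1}$, and hence in $L^2$. Every limit point $f\in H^{1/2}_+$ solves $(x-\bar z-2tL_{U+v_0})f=1$, and is unique by (\ref{unique}).

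Thus $W_j^*$ converges strongly on $L^2_+$, and $W_j$ converges weakly. The first identity in (\ref{kz}) shows in the same way that $W_jk_z$ is precompact, so $W_j$ converges strongly too. By interpolation and density, both sequences converge strongly on $H^\sigma_+$ for $|\sigma|<s+1$. Since $q_j(0)$ converges in $H^s$ by (\ref{psi}), so does $q_j=W_jq_j(0)$.

\underline{Weak convergence.} For $f\in H^\infty_+$, the numbers $\langle L_jf,f\rangle=\langle L_j(0)W_j^*f,W_j^*f\rangle$ converge. Hence so do the integrals $\int v_j|f|^2$. The functions $|f|^2$ span a dense subspace of $H^{-s}$, as one sees by polarization and multiplication of $f$ by $e^{i\xi x}$. By (\ref{growth}), $v_j$ converges weakly in $H^s$, and $\psi_j-M^{t_j}$ converges weakly in $H^{s+1}$. By Rellich's theorem and density, multiplication by $\psi_j$ converges strongly on $H^s$. Also $n_j=\Pi w_j$ has a weak limit $n$ in $H^{s+1}$.

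\underline{Strong convergence.} By (\ref{hq}), $h_j-n_j$ converges in $H^s$. By (\ref{neq}), so does $(D+a-\psi_j)n_j$. Hence $(D+a-\psi_j)(n_j-n)$ converges in $H^s$, and its weak limit is zero. Proposition \ref{p-coer}(b) gives $n_j\to n$ in $H^{s+1}$. Thus $h_j$ converges in $H^s$.

We apply this conclusion at each fixed time. The right side of (\ref{psit}) then converges in $H^{-2}$, pointwise and boundedly in time. Integration of (\ref{psit}) shows that $\psi_j-M^{t_j}$ converges in $H^{-2}$, and hence in $H^s$ by (\ref{growth}). Therefore $\Pi v_j=\psi_j-M^{t_j}+q_j$ converges in $H^s$.
\end{proof}

\section{Boundedness of the phase in Theorem \ref{th-phase}}\label{sec-bound}

From now on $\M=\R$. The symmetry $u(x,t)\mapsto u(-x,-t)$ allows us to assume that $t>0$. We first solve the linearized equation. We then estimate the resolvent at the wave, and finally integrate along a path of initial data.

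\subsection{Solution of the linearized BO equation}

Let $P_\eta(x)=\frac{\eta}{\pi(x^2+\eta^2)}$ be the Poisson kernel.

\begin{proposition}\label{p-lin}
Let $u$ be a solution from Proposition \ref{p-lax}, and let $\dot u$ solve
$$
\mathcal L\dot u:=\dot u_t-\partial_x(|D|\dot u-2u\dot u)=0,\qquad \dot u(0)=\dot v\in H^\infty\cap L^1 .
$$
Then, with convergence in $H^{-4}$,
\begin{equation}\label{linear}
\dot u(t)=\lim_{\eta\downarrow0}\frac1\pi\int_\R\dot v(y)\,(\eta-t\partial_x)\big|W(t)k_{y+i\eta}\big|^2\,dy .
\end{equation}
\end{proposition}

\begin{proof}
Let $f=Wk_{y+i\eta}$, $Q=|f|^2$, and $I=2\Im(\bar ff_x)$. By (\ref{bilinear}),
\begin{equation}\label{Qt}
Q_t=\partial_x(I-2uQ)+4\Re(\bar f\,\partial_xf_-).
\end{equation}
By (\ref{kz}), the function $\Xi=1-2tf_-$ equals $2tDf+(x-y+i\eta-2tu)f$. Consequently,
$$
\bar f\,\Xi=tI+(x-y-2tu)Q+i(\eta Q-tQ_x),\qquad
2\Re(\bar f_x\Xi)=(x-y-2tu)Q_x+\eta I .
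$$
Since $\bar f\,\Xi$ has only negative frequencies, $\partial_x\Re(\bar f\,\Xi)=|D|\Im(\bar f\,\Xi)$. Multiplying (\ref{Qt}) by $t$, we obtain
\begin{align*}
tQ_t&=\partial_x\big(\Re(\bar f\,\Xi)-(x-y)Q\big)-2\partial_x\Re(\bar f\,\Xi)+2\Re(\bar f_x\Xi)\\
&=-|D|(\eta Q-tQ_x)-Q-2tuQ_x+\eta I .
\end{align*}
Hence $\mathcal L(tQ_x)=\eta\,\partial_x(I-|D|Q)$. Together with (\ref{Qt}), this gives
$$
\mathcal L(\eta Q-tQ_x)=4\eta\Re(\bar f\,\partial_xf_-).
$$
The functions $k_{y+i\eta}$ are bounded in $H^{-1}$ uniformly in $y$ and $\eta$. The same is true of $f$ and $f_-$ on bounded time intervals. By (\ref{hardy}), the right side is $O(\eta)$ in $H^{-4}$.

So the expression under the limit in (\ref{linear}) solves the linearized equation up to an error $O(\eta\|\dot v\|_{L^1})$. Its initial value is $P_\eta*\dot v$, which tends to $\dot v$. The standard energy estimate in $H^{-4}$ completes the proof.
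\end{proof}

\subsection{The Birman--Schwinger operator at the wave}

Fix $x_0\in\R$, $t>0$, and $z=x_0+i$. For the solution with data $U+v$, define operators on $L^2(\R)$ by
$$
\mathcal R_v=-W^*k_zW\Pi,\qquad \Gamma_v=|k_z|\,W\Pi .
$$
Then $\Im\mathcal R_v=\Gamma_v^*\Gamma_v$. By Proposition \ref{p-virial} and (\ref{unique}), $\mathcal R_vF$ is the unique solution $f\in L^2_+$ of $(2tL_{U+v}+\bar z-x)f=\Pi F$. In particular,
\begin{equation}\label{resolvent}
\mathcal R_v=\mathcal R_0+2t\,\mathcal R_0\,v\,\mathcal R_v .
\end{equation}

\begin{proposition}\label{p-K}
Let $V\ge0$ be bounded with $A(V)<\infty$, and let $K=2tV^{1/2}\mathcal R_0V^{1/2}$. Then $K=K_0+K_1$, where $K_1$ has rank at most $4$ and, uniformly in $x_0$ and $t$,
$$
\|K_0\|_\HS+\tr\Im K\lesssim\|V\|_{L^2}+A(V).
$$
\end{proposition}

\begin{proof}
Let $\Theta=e^{ix}M/\bar M$. This is an inner function, and $D\Theta=U\Theta$. Let $E$ be the space of $L^2$ functions with frequencies in $[0,1]$. A function $f\in L^2_+$ is orthogonal to $\Theta L^2_+$ exactly when $f/M\in E$. Also $\|Mf\|^2_{L^2}=a\|f\|_{L^2}^2$ for $f\in E$. Hence
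$$
\Pi=\Theta\,\Pi\,\bar\Theta+a^{-1}M\,1_{[0,1]}(D)\,\bar M .
$$
By (\ref{M}),
\begin{equation}\label{diag}
L_U(\Theta f)=\Theta Df\quad(f\in H^1_+),\qquad L_U(Mf)=M(D-a)f\quad(f\in E).
\end{equation}
We insert (\ref{diag}) into the second form of $P$ in (\ref{P}), and use $|D|U=U^2-cU$. For $u=U^t$, this gives
$$
W\Pi=\Theta^te^{itD^2}\Pi\,\bar\Theta+a^{-1}M^te^{it(D^2-2aD)}1_{[0,1]}(D)\,\bar M .
$$
By van der Corput's lemma, the kernel of this operator is $O(t^{-1/2})$. Therefore
$$
\tr\Im K=2t\|\Gamma_0V^{1/2}\|_\HS^2\lesssim\|V\|_{L^1}.
$$

For $\Im\zeta=1$, let $S_\zeta F$ be the solution $f\in L^2_+$ of $(2tD+\bar\zeta-x)f=\Pi F$. In Fourier variables this is a first-order equation on $(0,\infty)$ with $\hat f(0)=0$. Solving it gives
\begin{equation}\label{S}
2tS_\zeta F(y)=i\int_0^\infty e^{i(y-\bar\zeta)\sigma/2t-i\sigma^2/4t}\,(\Pi F)(y-\sigma)\,d\sigma .
\end{equation}
The value $\hat f(\xi)$ depends only on $\hat F$ on $[0,\xi]$. It follows that $S_\zeta1_{[1,\infty)}(D)=e^{ix}S_{\zeta+2t}e^{-ix}$. It also follows that $S_\zeta F\in E$ for all $F\in E$ that satisfy the single linear condition $\widehat{S_\zeta F}(1)=0$. By (\ref{diag}), up to an operator of rank at most one,
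$$
\mathcal R_0=\Theta S_z\bar\Theta+a^{-1}M\big(S_{z-2at}-e^{ix}S_{z-2at+2t}\,e^{-ix}\big)\bar M .
$$
By (\ref{S}), the kernel of $2tS_\zeta$ is
$$
\frac1{2\pi}\int_0^\infty\frac{e^{i(y-\bar\zeta)\sigma/2t-i\sigma^2/4t}}{\sigma-(y-y')-i0}\,d\sigma .
$$
Appendix \ref{app} shows that this is a bounded function of $y$ alone, plus a term $O(1+|\log|y-y'||)$ with an absolute constant. The first part contributes an operator of rank one. We collect the four operators of rank one in $K_1$. The rest satisfies
$$
\|K_0\|_\HS^2\lesssim\iint V(y)V(y')\big(1+\log^2|y-y'|\big)\,dy\,dy'\lesssim\|V\|_{L^2}^2+A(V)^2. \qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{th-phase}(a)}

By Theorem \ref{th-main} with $s=0$ and by density, we may assume that $0\ne v_0\in C_c^\infty$. Choose $V\ge|v_0|$ with $\|V\|_{L^2}\le2\|v_0\|_{L^2}$ and $A(V)\le2A(v_0)$. We take $V$ to be the sum of a nonnegative $C_c^\infty$ function and a positive multiple of $(1+x^2)^{-1}$. If $\delta$ is small, Theorem \ref{th-main} applies to every real $v\in H^\infty$ with $|v|\le V$.

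For such $v$, put $J=v/V$ and $K_J=2tV^{1/2}\mathcal R_vV^{1/2}$. By (\ref{resolvent}), $(1-KJ)(1+K_JJ)=1$. Since $K$ is compact, $1-KJ$ and $1-JK$ are invertible, and
$$
K_J=K(1-JK)^{-1},\qquad \Im K_J=(1-K^*J)^{-1}(\Im K)(1-JK)^{-1}.
$$
In particular, $\Im K_J=2tV^{1/2}\Gamma_v^*\Gamma_vV^{1/2}$ is trace class. So $\Gamma_v$ has a kernel, and $\mathcal N(y)=\int|\Gamma_v(x,y)|^2dx$ satisfies $\int V\mathcal N<\infty$.

\underline{Variation of the phase.} Let $v$ move along a segment in this class, with velocity $\dot v=\dot JV$. Then $\dot\gamma=\Im(\Delta\dot u/\Delta u)$. We pair (\ref{linear}) with the kernel of $\Delta$ centered at $x_0$. This kernel and its derivative are $O(|k_z|^2)$, and $k_{y+i\eta}=-2\pi i\,\Pi P_\eta(\cdot-y)$. By Jensen's inequality,
$$
|\dot\gamma(x_0,t)|\lesssim\liminf_{\eta\downarrow0}\,(t+\eta)\int|\dot v(y)|\,\|\Gamma_vP_\eta(\cdot-y)\|_{L^2}^2\,dy
\le\liminf_{\eta\downarrow0}\,(t+\eta)\int(P_\eta*|\dot v|)\,\mathcal N .
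$$
For $\eta\le1$, the function $P_\eta*|\dot v|$ is dominated by a fixed multiple of $V$. Therefore
\begin{equation}\label{variation}
|\dot\gamma(x_0,t)|\lesssim 2t\int|\dot v|\,\mathcal N=\tr\big(|\dot J|\Im K_J\big).
\end{equation}

\underline{Spectral averaging.} We use the regularized determinant $\det_2$; see \cite[Chapter 9]{Sim}. On the convex set of admissible $J$, define
$$
\mathcal D(J)=-\Im\log{\det}_2(1-JK)+\tr(J\Im K),\qquad\mathcal D(0)=0 .
$$
The derivative of $-\log\det_2(1-JK)$ is $\tr(\dot J(K_J-K))$. Hence $\dot{\mathcal D}=\tr(\dot J\Im K_J)$, and $\mathcal D$ is increasing in $J$. We move from $v=0$ to $v=V$, and then from $V$ to $v_0$. On each segment $\dot J$ has a fixed sign, so (\ref{variation}) gives
$$
|\gamma(x_0,t)|\lesssim\big(\mathcal D(1)-\mathcal D(0)\big)+\big(\mathcal D(1)-\mathcal D(v_0/V)\big)\le2\big(\mathcal D(1)-\mathcal D(-1)\big).
$$

\underline{Counting eigenvalues.} Let $\mu_j$ be the nonzero eigenvalues of $K$, repeated according to algebraic multiplicity. In a triangularizing orthonormal system, one sees that $\Im\mu_j\ge0$ and $\sum\Im\mu_j\le\tr\Im K$. The product formula for $\det_2$ gives
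$$
\mathcal D(1)-\mathcal D(-1)=\sum_j\big(\arg(1+\mu_j)-\arg(1-\mu_j)-2\Im\mu_j\big)+2\tr\Im K .
$$
Each term of the sum is at most $2\pi$. It is at most $2\Im\mu_j$ when $|\Re\mu_j|\le\frac12$.

Suppose that $d$ eigenvalues satisfy $\Re\mu_j>\frac12$. Write $K$ on their root space as a triangular matrix. The off-diagonal parts of its real and imaginary parts have the same Hilbert--Schmidt norm, which is at most $\tr\Im K$. So the matrix ${\rm diag}(\Re\mu_j)\geq\frac12$ is the sum of a matrix of rank at most $8$ and a matrix of Hilbert--Schmidt norm at most $\|K_0\|_\HS+\tr\Im K$. Hence
$$
d\le8+4\big(\|K_0\|_\HS+\tr\Im K\big)^2 .
$$
The same bound holds for the eigenvalues with $\Re\mu_j<-\frac12$. Proposition \ref{p-K} now gives $|\gamma(x_0,t)|\lesssim1+A(v_0)^2$, which is Theorem \ref{th-phase}(a). \qed

\section{Growth of the phase in Theorem \ref{th-phase}}\label{sec-grow}

The next proposition says that, after averaging on the scale $t$, the phase is given by the d'Alembert formula $-\int_{x-ct-t}^{x-ct+t}Uv_0$, up to a bounded error.

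\begin{proposition}\label{p-wave}
Let $v_0\in H^\infty$ be sufficiently small in $H^1$. Let $\varphi$ be a real Schwartz function with frequencies in $[-1,1]$. Then, for all $T\ge1$,
$$
\Big|\int\gamma_x(x,T)\,\varphi\Big(\frac{x-cT}T\Big)dx-\int\Big(\varphi\Big(\frac yT+1\Big)-\varphi\Big(\frac yT-1\Big)\Big)U(y)v_0(y)\,dy\Big|\le C_\varphi .
$$
\end{proposition}

\begin{proof}
In this proof, $h$ and $w$ are given by (\ref{hw}) with $m$ in place of $\psi$, and $n=\Pi w$. By (\ref{defect}), $h=n+r$. By (\ref{apriori}) with $s=1$, the functions $h,r,n,w$ are small in $L^2$ for all times, and $m-M(x-ct+\gamma)$ is small in $L^\infty$. In particular, $\log m$ and $1/m$ are bounded and holomorphic, and
\begin{equation}\label{logm}
m-1=D\log m-h/m .
\end{equation}

Let $\mathsf P$ be the projection onto $|\xi|\le1/T$. We write $F\approx G$ if $\|\mathsf P(F-G)\|_{L^2}\lesssim T^{-1/2}$. Functions bounded in $L^1$, and derivatives of functions bounded in $L^2$, are $\approx0$.

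By (\ref{logm}), a smooth truncation of $m-1$ to frequencies $O(1/T)$ is $O(T^{-1/2})$ in $L^\infty$. If two functions have only nonnegative frequencies, then $\mathsf P$ of their product depends only on their frequencies in $[0,1/T]$. Hence, for $f$ bounded in $L^2_+$,
\begin{equation}\label{rules}
mf\approx f,\qquad\|\mathsf P((m-1)f_x)\|_{L^2}+\|\mathsf P(m_xf)\|_{L^2}+\|\mathsf P(n_xf)\|_{L^2}\lesssim T^{-3/2}.
\end{equation}
We follow the density $Y=r\bar m$ and its parts $Y^+=\Pi Y$ and $Y^-=\Pi_-Y$.

\underline{Transport of $Y$.} We have $r_-=Y^-$ and $\overline{m_-}=a(m-1)+n$. So (\ref{bilinear}) reads
$$
Y_t=\partial_x\big(DY+2r(\overline{Dm}-u\bar m)\big)+2\bar m\,Y^-_x+2r\,(am+n)_x .
$$
Here $\overline{Dm}-u\bar m=\bar h-w-au$, and $ru=Y+(m-1)r\approx Y$. By (\ref{rules}) and its complex conjugate,
$$
\|\mathsf P(Y_t+2aY_x-2Y^-_x)\|_{L^2}\lesssim T^{-3/2}.
$$
Since $2a=c+1$, integration over $[0,T]$ gives $Y^\pm(x,T)\approx Y^\pm(x-(c\pm1)T,0)$.

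\underline{Initial value of $Y$.} At $t=0$ we have $Y\approx r\bar M$. By (\ref{r}),
$$
\langle r,f\rangle=\langle v_0,(L_U+a)f\rangle-\langle v_0m,f\rangle,\qquad f\in H^1_+ .
$$
If $b$ has frequencies in $[0,1/T]$, we take $f=Mb$. Then $(L_U+a)f=MDb$ by (\ref{diag}). If $b$ has frequencies in $[-1/T,0]$, we take $f=(M-1)b=-\rho Me^{ix}b$. Then $(L_U+a)f=(M-1)(D+1)b$. In both cases $\langle r\bar M,b\rangle=\langle r,f\rangle$. Since $|M|^2=aU$ and $|M-1|^2=(a-1)U$, we obtain
$$
Y^+(\cdot,0)\approx-a\,\Pi(Uv_0),\qquad Y^-(\cdot,0)\approx-(a-1)\,\Pi_-(Uv_0).
$$

\underline{The phase in terms of $Y$.} Let $\vartheta=\arg(m-a)$. Since $M-a=-a\rho\,\Theta$, a branch of $\vartheta$ differs from $x-ct+\gamma$ by a uniformly bounded function. From (\ref{aux}), $|m-1|^2=(a-1)u+w$, and $w=n+\bar n$, we get
$$
\big(a(a-1)+w\big)(\vartheta_x-u)=\Re\big(Y-ar-(m-a)n\big).
$$
Equation (\ref{neq}) with $Z=Y-ar$, together with (\ref{rules}), gives $(a-1)n\approx Y^+-\overline{Y^-}-ar$. Hence
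$$
\vartheta_x-u\approx\frac{2\Re(Y^+-ar)}{a(a-1)},\qquad \Re h\approx\frac{\Re(Y^+-Y^--r)}{a-1}.
$$
By (\ref{logm}) and (\ref{rules}), $u-1-2\partial_x\arg m=-2\Re(h/m)\approx-2\Re h$. Adding these relations, we find a uniformly bounded function $G$ such that, at time $T$,
$$
\gamma_x-G_x\approx-\frac2a\Re Y^++\frac2{a-1}\Re Y^-\approx(Uv_0)(x-(c+1)T)-(Uv_0)(x-(c-1)T).
$$
It remains to pair this with $\varphi((x-cT)/T)$. This function has $L^2$ norm $O(T^{1/2})$, and its derivative has $L^1$ norm $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-phase}(b)]
Let $\hat\chi$ be a nonzero, even, nonnegative $C_c^\infty$ function supported in $0<|\xi|<1$. Define $\varphi$ by $\hat\varphi=\hat\chi/(2i\sin\xi)$, so that $\chi=\varphi(\cdot+1)-\varphi(\cdot-1)$. Then $\chi(0)>0$. For $\alpha<1$ we also have $\int\chi(y)|y|^{-\alpha}dy>0$, because the Fourier transform of $|y|^{-\alpha}$ is positive.

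Since $U-1$ has a bounded primitive, integration by parts gives
$$
\int\chi(y/T)\,U(y)v_0(y)\,dy=\sigma\int\chi(y/T)(1+y^2)^{-\alpha/2}\,dy+O(1).
$$
As $T\to\infty$, this is asymptotic to a positive multiple of $T^{1-\alpha}$ if $\alpha<1$, and of $\log T$ if $\alpha=1$. On the other hand, the first integral in Proposition \ref{p-wave} is bounded both by $\|\gamma\|_{L^\infty}\|\varphi'\|_{L^1}$ and by $T^{-1/2}\|\gamma\|_{L^2}\|\varphi'\|_{L^2}$. This proves the assertion.
\end{proof}

\appendix

\section{The kernel estimate in Proposition \ref{p-K}}\label{app}

Let $e(\sigma)=e^{i(p_1\sigma+p_2\sigma^2)-\mu\sigma}$, where $p_1,p_2\in\R$ and $\mu>0$. We show that, for real $d\ne0$,
\begin{equation}\label{kernel}
\Big|\int_0^\infty\frac{e(\sigma)\,d\sigma}{\sigma-d-i0}-\int_1^\infty\frac{e(\sigma)\,d\sigma}{\sigma}\Big|\le C\big(1+|\log|d||\big),
\end{equation}
with an absolute constant $C$. In Proposition \ref{p-K} we have $d=y-y'$, while $e$ does not depend on $y'$.

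Put $R=2|d|+1$. On $\sigma>R$, the two integrands differ by $O(|d|/\sigma^2)$, which contributes $O(1)$. The part $1<\sigma<R$ of the second integral is at most $\log R$. The part of the first integral with $\sigma<R$ and $|\sigma-d|\ge|d|/2$ is $O(1+\log(R/|d|))$.

There remains the interval $|\sigma-d|<d/2$ when $d>0$. The delta function contributes at most $\pi$. Replacing $e^{-\mu\sigma}$ by $e^{-\mu d}$ costs at most $\mu de^{-\mu d/2}=O(1)$. What is left is bounded by
$$
2\,\Big|\int_0^{d/2}e^{ip_2\sigma^2}\,\frac{\sin(p\sigma)}\sigma\,d\sigma\Big|,\qquad p=p_1+2p_2d .
$$
This is the quadratic case of an estimate of Stein and Wainger \cite{SW}. For $\sigma<|p_2|^{-1/2}$, we replace $e^{ip_2\sigma^2}$ by $1$ at a cost $O(1)$ and use the boundedness of the sine integral. For $\sigma>|p_2|^{-1/2}$, van der Corput's lemma gives $O(1)$. This proves (\ref{kernel}).

\end{document}
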